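\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\af}{\mathfrak a}
\newcommand{\gf}{\mathfrak g}
\newcommand{\hf}{\mathfrak h}
\newcommand{\kf}{\mathfrak k}
\newcommand{\pf}{\mathfrak p}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bs}{\backslash}
\newcommand{\tX}{\widetilde X}
\newcommand{\cu}{\mathrm{cus}}
\newcommand{\res}{\mathrm{res}}
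\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert#1\rvert\!\rvert\!\rvert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[A short proof of the Weyl law]{A short proof of the Weyl law for
congruence subgroups and arbitrary $K_\infty$-types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a torsion free congruence subgroup of a connected reductive
group $G$ over $\Q$. W.~M\"uller proved that, for each $K_\infty$-type, the
cuspidal spectrum of $\Gamma$ obeys Weyl's law and the residual spectrum grows
more slowly, provided that $G$ has property (L) of Finis and Lapid. We give a
short proof which uses no trace formula, no Eisenstein series and no
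$L$-functions. It does not need property (L), and therefore establishes Sarnak's
conjecture for every $G$. It also improves the bound for the residual spectrum.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over $\Q$, and let $G_\infty=G(\R)^1$ be
the subgroup of $G(\R)$ on which all rational characters have absolute value
one. Fix a maximal compact subgroup $K_\infty\subset G_\infty$ and put
$\tX=G_\infty/K_\infty$, $n=\dim\tX$. Let $\Gamma\subset G(\Q)$ be a torsion
free congruence subgroup and $X=\Gamma\bs\tX$. An irreducible unitary
representation $(\nu,V_\nu)$ of $K_\infty$ defines a vector bundle $E_\nu$ over
$\tX$ and over $X$, and
\[
L^2(X,E_\nu)=\bigl(L^2(\Gamma\bs G_\infty)\otimes V_\nu\bigr)^{K_\infty}.
\]
The negative of the Casimir element acts on this space as an operator
$\Delta_\nu$, which differs from the Bochner--Laplace operator by a constant.
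The discrete part of $L^2(\Gamma\bs G_\infty)$ is the orthogonal sum of the
cuspidal and the residual subspace. We write $L^2_{\cu}(X,E_\nu)$ and
$L^2_{\res}(X,E_\nu)$ for the corresponding spaces of sections, and
$N_{\Gamma,\cu}(\lambda;\nu)$ and $N_{\Gamma,\res}(\lambda;\nu)$ for the number
of eigenvalues $\le\lambda$ of $\Delta_\nu$ in them, counted with multiplicity.

Sarnak \cite{Sa} conjectured that $N_{\Gamma,\cu}$ has the asymptotic behavior
that it would have if $X$ were compact, and that $N_{\Gamma,\res}$ is of smaller
order. The cuspidal statement was proved by Selberg \cite{Se} for $\SL(2)$, by
Miller \cite{Mil} for $\SL(3,\Z)$ and trivial $\nu$, and by M\"uller \cite{Mu2}
for $\SL(N)$. Donnelly \cite{Do} obtained the upper bound in general.
Lindenstrauss and Venkatesh \cite{LV} treated split adjoint groups and trivial
$\nu$ by constructing operators with cuspidal image. Maiti \cite{Ma} extended
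their result to arbitrary $\nu$, and Finis and Lapid \cite{FL2} obtained a power
saving in the spherical case for simply connected Chevalley groups.

The last three papers give no bound for the residual spectrum, and in \cite{FL2}
this is named as an open problem. A polynomial bound is due to M\"uller
\cite{Mu1}; see also \cite{Ji}. Under a hypothesis on intertwining operators,
the work of Finis and Matz \cite{FM} gives $O(\lambda^{(n-2)/2})$ in the
spherical case for the groups considered there. Finally, M\"uller
\cite[Theorem 1.2]{Mu3} proved both parts of the conjecture for all $\nu$, with
the residual bound $O(1+\lambda^{(n-1)/2})$, for groups with property (L). This
is a condition on automorphic $L$-functions, which is known for inner forms of
$\GL(N)$, quasi-split classical groups and $G_2$ \cite{FL1}. His proof uses the
fine spectral expansion of the Arthur trace formula, the asymptotics of weighted
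orbital integrals, estimates for local and global intertwining operators, and
Langlands' construction of the residual spectrum.

The purpose of this paper is to give a proof which needs none of these. Let
$r_0$ be the $\Q$-rank of the derived group of $G$.

\begin{theo}\label{main}
Let $G$ be any connected reductive group over $\Q$ and $\Gamma\subset G(\Q)$ a
torsion free congruence subgroup. Then for every $\nu$ we have
\begin{equation}\label{weyl}
N_{\Gamma,\cu}(\lambda;\nu)\sim
\frac{\dim(\nu)\vol(X)}{(4\pi)^{n/2}\,\Gamma(\frac n2+1)}\,\lambda^{n/2},
\qquad\lambda\to\infty,
\end{equation}
and
\begin{equation}\label{resid}
N_{\Gamma,\res}(\lambda;\nu)\ll\lambda^{(n-2)/2}(\log\lambda)^{r_0},
\qquad\lambda\ge2.
\end{equation}
\end{theo}

The exponent $(n-2)/2$ cannot be lowered in general: take $G=\SL(2)\times G'$
and cusp forms on $G'$, viewed as functions on $G$. As a special case we recover
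the main theorem of \cite{Mu3}, without its hypothesis.

\begin{cor}
Let $G_0$ be a connected reductive group over a number field $F$ and
$G=\Res_{F/\Q}G_0$. For all $\Gamma$ and $\nu$ as above, \eqref{weyl} holds, and
$N_{\Gamma,\res}(\lambda;\nu)\ll1+\lambda^{(n-1)/2}$ for $\lambda>0$.
\end{cor}

We now describe the method. Both parts rest on one identity
(Lemma \ref{lem-root}): on constant terms along a parabolic subgroup,
translation by the split component is a root of a polynomial whose coefficients
are operators of finite propagation.

For the Weyl law we follow Lindenstrauss and Venkatesh, using Arthur's
multipliers for general $\nu$ as Maiti does. The same translation is a root of a
second polynomial, whose coefficients are Hecke operators. So the resultant of
the two polynomials has cuspidal image. Bessel's inequality shows that the two
sets of coefficients are asymptotically independent at high frequency. It
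follows that at almost every point of $X$ the cusp forms account for the leading
term of the heat kernel. Dominated convergence then gives the asymptotics of the
cuspidal heat trace.

For the residual spectrum, consider first a hyperbolic surface. The constant
term of a residual form contains $y^{1/2-s}$, $s>0$, but not $y^{1/2+s}$. Thus
it gives an outgoing solution of the wave equation, and is an eigenvector of the
Lax--Phillips semigroup \cite{LP}. In higher rank we use waves with several time
variables, as did Semenov-Tian-Shansky \cite{ST}. We construct a weighted norm
on the span of the residual forms in which one time step is a strict
contraction, up to a term of controlled Hilbert--Schmidt norm. Since the
eigenvalues of the time step are bounded below, this bounds the dimension. The
weight is an escape function in the sense of the theory of resonances \cite{HS}.
Finiteness is also derived from convolution equations and conditions on
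exponents in \cite{BL}. The saving of two powers of $\sqrt\lambda$ has a known
source: residual forms are not tempered \cite{Wa}, and non-tempered parameters
lie near the walls \cite{DKV}. To our knowledge the counting argument of
Section \ref{sec-res} is new.

The results which we quote are reduction theory, basic facts about infinitesimal
characters, the Plancherel formulas of Harish-Chandra and Macdonald, Arthur's
multiplier theorem, the Satake isomorphism, Langlands' criterion for square
integrability, the local heat asymptotics and Karamata's theorem. We use no
result of \cite{Mu3}, \cite{LV}, \cite{Ma} or \cite{Do}.

\section{Preliminaries}

If $r_0=0$, then $X$ is compact, there is no residual spectrum, and \eqref{weyl}
is the classical Weyl law. So we assume that $r_0\ge1$. Implied constants may
depend on $G$, $\Gamma$, $\nu$ and on auxiliary data which are fixed once and
for all.

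We have $G(\R)=A_G\times G_\infty$ with a central vector group $A_G$, and we let
$G(\R)$ act on $G_\infty$ and $\tX$ through the second factor. Let
$\gf=\kf\oplus\pf$ be the Cartan decomposition of $\Lie G_\infty$, with
involution $\theta$. The metric and the Casimir element are defined by a
bilinear form $B$ on $\gf$ which is invariant under $G_\infty$ and $\theta$,
positive definite on $\pf$ and negative definite on $\kf$. Let $o\in\tX$ be the
base point and $B_r(x)$ the ball of radius $r$ about $x\in\tX$. Sections of
$E_\nu$ are regarded as $K_\infty$-equivariant functions $G_\infty\to V_\nu$.

Let $S_0$ be a maximal $\Q$-split torus of the derived group. After conjugating
$K_\infty$ we may assume that $\af_0=\Lie S_0(\R)$ lies in $\pf$. Let
$P_0=M_0N_0$ be a minimal rational parabolic subgroup, where $M_0$ is the
centralizer of $S_0$. Denote by $\Delta_0$ the set of simple roots, by
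$\varpi_\alpha$, $\alpha\in\Delta_0$, the dual basis of $\af_0$, by $\af_0^+$
the closed cone spanned by this basis, and by $\rho$ the half-sum of the
positive roots with multiplicities. For a proper standard parabolic subgroup
$P=M_PN_P$, let $\Delta_P\subset\Delta_0$ be the set of simple roots which occur
in $N_P$. Put
\[
\af_P=\sum_{\alpha\in\Delta_P}\R\varpi_\alpha,\qquad
d_P(H)=\min_{\alpha\in\Delta_P}\alpha(H)\quad(H\in\af_0^+).
\]

Choose a maximal abelian subspace $\af\subset\pf$ containing $\af_0$. An element
of $\af$ is \emph{singular} if some root of $(\gf,\af)$ vanishes on it, and
\emph{regular} otherwise. Let $\mathfrak b$ be a Cartan subalgebra of the
centralizer of $\af$ in $\kf$, and put $\hf=i\mathfrak b\oplus\af$. The form $B$
is a Euclidean inner product $\langle\,,\rangle$ on $\hf$, invariant under the
Weyl group $W$ of $(\gf_\C,\hf_\C)$. We extend it bilinearly and identify
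$\hf_\C$ with its dual. Real and imaginary parts are taken with respect to
$\hf$.

A character of the center $\cZ(\gf_\C)$ of the enveloping algebra has a
\emph{parameter} $\Lambda\in\hf_\C$, unique up to $W$. By the subrepresentation
theorem \cite[Ch.~VIII]{Kn}, the parameter $\Lambda_\pi$ of an irreducible
admissible representation $\pi$ can be chosen with $\Im\Lambda_\pi\in\af$. The
same holds for the groups $M_P(\R)\cap G_\infty$. There is a constant $C_\nu$
such that for all irreducible unitary $\pi$ with
$(\cH_\pi\otimes V_\nu)^{K_\infty}\ne0$ we have
\begin{equation}\label{unitary}
\theta\overline{\Lambda_\pi}\in W\Lambda_\pi,\qquad|\Re\Lambda_\pi|\le C_\nu.
\end{equation}
The first relation holds because $\pi$ is Hermitian. The second follows from the
Langlands classification: only finitely many discrete series of Levi subgroups
are compatible with $\nu$, and the real part of the Langlands exponent of a
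unitary representation is bounded \cite[IV.5.2]{BW}. In particular, $\Delta_\nu$
acts on $(\cH_\pi\otimes V_\nu)^{K_\infty}$ by a scalar $|\Lambda_\pi|^2+O(1)$.

For a $W$-invariant function $m$ on $\hf_\C$ put
\[
\|m\|_2^2=\int|m(\Lambda_\pi)|^2\dim(\cH_\pi\otimes V_\nu)^{K_\infty}\,d\pi,
\qquad\|m\|_{2,1}=\|(1+|\cdot|)\,m\|_2,
\]
where $d\pi$ is the Plancherel measure of $G_\infty$. Harish-Chandra's explicit
product formula for this measure \cite{HC} gives
\begin{equation}\label{planch}
\|m\|_2^2\ll\sum_{(Q,\sigma)}\int_{\Lie A_Q}|m(\Lambda_\sigma+i\lambda)|^2
\prod_\beta(1+|\beta(\lambda)|)\,d\lambda.
\end{equation}
The sum is finite. Here $Q=M_QA_QN_Q$ is a real parabolic subgroup with
$\Lie A_Q\subset\af$, $\sigma$ is a discrete series representation of $M_Q$ with
parameter $\Lambda_\sigma\in\hf$, and $\beta$ runs over the roots of $A_Q$ in
$N_Q$, with multiplicities. The number $\dim A_Q+\dim N_Q$ equals $n$ if $Q$ is
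minimal. Otherwise it is at most $n-2$, because the symmetric space of $M_Q$
then has dimension at least two.

\section{Arithmetic manifolds}

In this section we put reduction theory in the form in which it will be used.
For a measurable function $\phi\ge0$ on $X$, a compact set
$\Omega\subset G_\infty$, $q\in G(\Q)$ and $H\in\af_0^+$, let
\[
I_\Omega\phi(q,H)=e^{-2\rho(H)}\int_\Omega\phi(qe^Hg)\,dg.
\]

\begin{lem}\label{lem-red}
For every $\Omega$ and $q$ we have
\begin{equation}\label{red1}
\sup_{H\in\af_0^+}I_\Omega\phi(q,H)+\int_{\af_0^+}I_\Omega\phi(q,H)\,dH
\ll_{\Omega,q}\int_X\phi.
\end{equation}
There are a finite set $\cQ\subset G(\Q)$ and a compact set $\Omega_0$ such that
\begin{equation}\label{red2}
\int_X\phi\ll\sum_{q\in\cQ}\int_{\af_0^+}I_{\Omega_0}\phi(q,H)\,dH.
\end{equation}
\end{lem}

\begin{proof}
In the coordinates $g=ule^Hk$, with $u\in N_0(\R)$, $l\in M_0(\R)^1$,
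$H\in\af_0$ and $k\in K_\infty$, the Haar measure is
$e^{-2\rho(H)}du\,dl\,dH\,dk$. A Siegel set $\mathfrak S$ is obtained by
confining $u$ and $l$ to compact sets and $H$ to a translate of $\af_0^+$. By
\cite[\S\S13, 15]{Bo}, each map $q\mathfrak S\to\Gamma\bs G_\infty$ has fibers
of bounded cardinality, and $G_\infty=\Gamma\cQ\mathfrak S$ for suitable $\cQ$
and $\mathfrak S$.

Let $\mathcal F$ be a bounded fundamental domain for $q^{-1}\Gamma q\cap N_0$ in
$N_0(\R)$. The sets $e^{-H}\mathcal Fe^H$, $H\in\af_0^+$, are uniformly bounded.
So if $\omega\subset N_0(\R)$ is compact and large enough, $e^H\omega e^{-H}$
contains $\gg e^{2\rho(H)}$ translates of $\mathcal F$ by this lattice and meets
$\ll e^{2\rho(H)}$ of them. Hence
\[
\int_\omega\phi(qe^Hug)\,du\asymp\int_{\mathcal F}\phi(que^Hg)\,du,
\qquad g\in G_\infty.
\]
Let $\mathfrak S_C(H)$ be the part of $\mathfrak S$ where the
$\af_0$-coordinate is within distance $C$ of $H$. It follows that
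$I_\Omega\phi(q,H)\ll\int_{\mathfrak S_C(H)}\phi(qg)\,dg$ if $\mathfrak S$ and
$C$ are large in terms of $\Omega$. The reverse inequality holds if $\Omega$ is
large in terms of $\mathfrak S$ and $C$. These two inequalities and their
integrals over $H$ give the lemma.
\end{proof}

From now on $\cQ$ and $\Omega_0$ are fixed.

\begin{lem}\label{lem-ball}
For every compact $\Omega$ there is a compact $\Omega'$ such that
\[
\int_{B_r(qe^Hgo)}\phi\ll_\Omega(r+e^{-\alpha(H)})
\int_{\Omega'}\phi(qe^Hg')\,dg'
\]
for all $q\in\cQ$, $H\in\af_0^+$, $g\in\Omega$, $\alpha\in\Delta_0$ and
$0<r\le1$.
\end{lem}

\begin{proof}
Choose $Z\neq0$ in the root space of $\alpha$ with $\exp Z\in q^{-1}\Gamma q$.
The points $qe^H\exp(je^{-\alpha(H)}Z)go$, for integers
$0\le j\le e^{\alpha(H)}$, are equivalent under $\Gamma$. Since a nontrivial
unipotent element has no fixed point in $\tX$, the curve $s\mapsto\exp(sZ)go$,
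$0\le s\le1$, is an embedding. By compactness it is bi-Lipschitz, uniformly in
$g\in\Omega$. So we can select $\gg\min(r^{-1},e^{\alpha(H)})$ of these points
whose $r$-balls are disjoint. These balls lie in $qe^H\Omega'o$ for a fixed
compact set $\Omega'=\Omega'K_\infty$, and $\phi$ has the same integral over
each of them.
\end{proof}

Let $h(x)$ be the distance in $X$ from $x$ to the image of $o$.

\begin{lem}\label{lem-height}
Suppose that $B$ is the Killing form on $[\gf,\gf]$. Then $h(qe^Hg)=|H|+O(1)$
for $q\in\cQ$, $H\in\af_0^+$ and $g$ in a compact set.
\end{lem}

\begin{proof}
We may take $g=1$, and only the lower bound needs proof. Let
$H_0\colon\tX\to\af_0$ be the $\af_0$-coordinate. The determinants of $M_0$ on
the root spaces are rational characters, so the Killing form makes $\af_0$
orthogonal to $\Lie M_0(\R)^1$, as well as to $\Lie N_0(\R)$. Hence $H_0$ is
$1$-Lipschitz.

Let $\Delta_P=\{\alpha\}$, and let $v$ be a rational generator of the top
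exterior power of $\Lie N_P$. For a $K_\infty$-invariant norm we have
$\|\Ad(g^{-1})v\|=e^{-c\langle\varpi_\alpha,H_0(go)\rangle}\|v\|$ for all $g$,
with some $c>0$. For $\gamma\in q^{-1}\Gamma$ the vectors $\Ad(\gamma^{-1})v$
are nonzero elements of a fixed lattice. Therefore
$\langle\varpi_\alpha,H_0(\gamma o)\rangle$ is bounded above, and
\[
|H|\,d(e^Ho,\gamma o)\ge\langle H,H-H_0(\gamma o)\rangle\ge|H|^2-C|H|.
\]
Now take the infimum over $\gamma$.
\end{proof}

\section{Multipliers and constant terms}

A \emph{multiplier of radius $r$} is a function
$m(\Lambda)=\int_\hf e^{\langle\Lambda,y\rangle}d\omega(y)$, where $\omega$ is a
$W$-invariant complex measure supported in $|y|\le r$. We call it \emph{smooth}
if $\omega$ has a smooth density. Let $\|m\|_\infty$ be the supremum of $|m|$ on
$|\Re\Lambda|\le C_\nu$. If $\cH$ is a unitary representation of $G_\infty$, we
let $m$ act on $(\cH\otimes V_\nu)^{K_\infty}$ by the scalars $m(\Lambda_\pi)$
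in a decomposition into irreducibles. By \eqref{unitary} this operator has norm
at most $\|m\|_\infty$, and its adjoint is the multiplier attached to
$\theta_*\overline\omega$. So the multipliers act as a commutative $*$-algebra.

We need Arthur's multiplier theorem \cite[Theorem III.4.2]{Ar1},
\cite[\S20]{Ar2}; an elementary construction of the multipliers is given in
\cite{De}. It states the following. \emph{Let $k\in C_c^\infty(G_\infty)$ be
left and right $K_\infty$-finite and supported in $\{g:d(go,o)\le s\}$, and let
$m$ be a multiplier of radius $r$. Then there is a function $k_m$ of the same
kind, supported in $\{g:d(go,o)\le s+r\}$, with
$\pi(k_m)=m(\Lambda_\pi)\pi(k)$ for all irreducible admissible $\pi$.}

Let $k$ run through an approximate identity for our $K_\infty$-type. We see that
for $f\in L^2(\tX,E_\nu)$ the restriction of $mf$ to an open set depends only on
the restriction of $f$ to the $r$-neighborhood of this set. Thus $m$ extends to
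all locally square integrable sections on $\tX$, and commutes with left
translations. On $L^2(\Gamma\bs G_\infty)$ and $L^2(N_P(\R)\bs G_\infty)$ the
extension agrees with the spectral definition, since both turn convolution with
$k$ into convolution with $k_m$.

\begin{lem}\label{lem-cut}
Let $r>0$ be sufficiently small. For $\mu\ge1$ there are smooth multipliers
$m_\mu$ of radius $r/\mu$ and $m'_\mu$ of radius $r$ with the following
properties.
\begin{enumerate}
\item $|m_\mu(\Lambda)|\ge1$ if $|\Lambda|\le\mu$.
\item $|m'_\mu(\Lambda)|\ge1$ if $|\Lambda|\le\mu$, $|\Re\Lambda|\le C_\nu$, and
$\Im\Lambda$ is $W$-conjugate to a singular element of $\af$.
\item $\|m'_\mu\|_\infty\ll1$, uniformly in $r$ and $\mu$.
\item $\|m_\mu\|_2^2\ll_r\mu^n$, $\|m'_\mu\|_2^2\ll_r\mu^{n-2}$, and
$\|m_\mu\|_{2,1}^2+\|m'_\mu\|_{2,1}^2\ll_r\mu^{n+2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\psi$ be a multiplier of radius $1/2$ with a smooth radial density, such
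that $\psi(0)=2$ and $\psi\ge0$ on $i\hf$. It decreases rapidly when
$\Re\Lambda$ is bounded. Let $S$ run over the $W$-translates of the root
hyperplanes of $\af$, and let $p_S$ be the orthogonal projection of $\hf$ with
kernel $S$. Put
\[
m_\mu(\Lambda)=\psi(r\Lambda/\mu),\qquad
m'_\mu(\Lambda)=m_\mu(\Lambda)\sum_S\psi(r\,p_S\Lambda).
\]
Then (1) and (3) are clear. In the situation of (2), replacing $\Lambda$ by
$i\Im\Lambda$ changes the sum by $O(r)$. After this change all terms are
nonnegative and one of them equals $2$. This proves (2).

All estimates in (4) are immediate from \eqref{planch}, except for the
contribution of minimal $Q$ to $\|m'_\mu\|_2^2$. An element of $S$ is
annihilated by more roots of $\hf_\C$ than a regular element of $\af$ is. So the
subspace $S\cap\af$ consists of singular elements, and lies in the kernel of one
root $\beta$ of $\af$. Therefore $|\beta(\lambda)|\ll|p_S\lambda|$ for
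$\lambda\in\af$, and the term indexed by $S$ decreases rapidly in
$\beta(\lambda)$. Compared with the bound $\mu^n$, this saves a factor $\mu$ in
the range of integration and another one in the density.
\end{proof}

For a section $f$ on $X$ and $q\in G(\Q)$ define the constant term
\[
f_{P,q}(g)=\int_{(q^{-1}\Gamma q\cap N_P)\bs N_P(\R)}f(qug)\,du,
\]
where the measure has mass one. The section is cuspidal if all these functions
vanish. Multipliers commute with the formation of constant terms.

\begin{lem}\label{lem-point}
There is a compact set $\Omega_1\supset\Omega_0$ with the following property.
Let $m$ be a smooth multiplier of radius $r\le1$ and $f\in L^2(X,E_\nu)$. For
$q\in\cQ$, $H\in\af_0^+$ and $\alpha\in\Delta_0$ put
\[
J=(r+e^{-\alpha(H)})\int_{\Omega_1}|f(qe^Hg')|^2\,dg'.
\]
Then for $g\in\Omega_0$ and every proper standard $P$ we have
\begin{align}
|mf(qe^Hg)|^2&\ll\|m\|_2^2\,J,\label{pt1}\\
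|mf(qe^Hg)-(mf)_{P,q}(e^Hg)|^2&\ll e^{-2d_P(H)}\|m\|_{2,1}^2\,J.\label{pt2}
\end{align}
\end{lem}

\begin{proof}
By the Plancherel theorem, $m$ is convolution with a smooth kernel of $L^2$-norm
$\ll\|m\|_2$, whose first derivatives have $L^2$-norm $\ll\|m\|_{2,1}$. The
kernel is supported over $B_r(o)$. The Cauchy--Schwarz inequality and
Lemma \ref{lem-ball} give \eqref{pt1}. In the same way, the left invariant first
derivatives of $mf$ are $\ll\|m\|_{2,1}J^{1/2}$ on $qe^H\Omega$, for any given
compact $\Omega$ and large enough $\Omega_1$. For $u$ in a bounded fundamental
domain in $N_P(\R)$ we have $que^Hg=qe^H(e^{-H}ue^H)g$, and $e^{-H}ue^H$ is
within $O(e^{-d_P(H)})$ of the identity. So \eqref{pt2} follows from the mean
value theorem.
\end{proof}

For $\eta\in\hf$ define a polynomial in $z$ by
\begin{equation}\label{poly}
\cP_\eta(z)=\prod_{w\in W}\bigl(z-e^{\langle\Lambda,w\eta\rangle}\bigr)
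=\sum_{j=0}^{|W|}c_j^\eta(\Lambda)\,z^{|W|-j}.
\end{equation}
The coefficient $c_j^\eta$ is a multiplier of radius $j|\eta|$. For
$\eta\in\af_P$ put $(S_\eta f)(g)=e^{-\rho(\eta)}f(e^\eta g)$.

\begin{lem}\label{lem-root}
Let $\eta\in\af_P$. Then $\cP_\eta(S_\eta)f=0$ for every locally square
integrable section $f$ on $\tX$ which is left invariant under $N_P(\R)$.
\end{lem}

\begin{proof}
By finite propagation we may assume that $f$ is square integrable on
$N_P(\R)\bs G_\infty$. The representation $L^2(N_P(\R)\bs G_\infty)$ is
unitarily induced from the regular representation of $M=M_P(\R)\cap G_\infty$.
So it is a direct integral of representations $\Ind\sigma$, with $\sigma$ an
irreducible unitary representation of $M$. If $\sigma$ has parameter $\Lambda$,
then so does $\Ind\sigma$, and $S_\eta$ acts on $\Ind\sigma$ by
$\sigma(e^\eta)=e^{\langle\Lambda,\eta\rangle}$. This is a root of \eqref{poly}.
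\end{proof}

\section{The residual spectrum}\label{sec-res}

In this section we prove the following bound.

\begin{prop}\label{prop-res}
Let $\mu\ge2$, and let $f_1,\dots,f_d\in L^2_{\res}(X,E_\nu)$ be orthonormal
eigensections of $\cZ(\gf_\C)$ whose parameters satisfy $|\Lambda_i|\le\mu$.
Then $d\ll\mu^{n-2}(\log\mu)^{r_0}$.
\end{prop}

The statement does not depend on the choice of $B$. So in this section we take
$B$ as in Lemma \ref{lem-height}, and we fix $C_0$ with
$\bigl|h(qe^Hg)-|H|\bigr|\le C_0$ for $q\in\cQ$, $H\in\af_0^+$ and
$g\in\Omega_1$. We begin with two consequences of square integrability.

\begin{lem}\label{lem-exp}
Let $f\in L^2(X,E_\nu)$ be an eigensection of $\cZ(\gf_\C)$ with parameter
$\Lambda$.
\begin{enumerate}
\item Suppose that $W'\subset W$ contains every $w$ such that
$\Re\langle\Lambda,w\varpi_\alpha\rangle<0$ for all $\alpha\in\Delta_P$. Then
\[
\prod_{w\in W'}\bigl(1-e^{\langle\Lambda,w\eta\rangle}S_{-\eta}\bigr)^{|W|}
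f_{P,q}=0,\qquad\eta\in\af_P.
\]
\item If $f$ is not cuspidal, then $\Im\Lambda$ is $W$-conjugate to a singular
element of $\af$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $f$ is an automorphic form, the functions $S_\eta f_{P,q}$,
$\eta\in\af_P$, span a finite dimensional space $\mathcal U$. The joint
eigenvalues of the $S_\eta$ on $\mathcal U$ have the form $e^{\chi(\eta)}$, and
the linear forms $\chi$ are called exponents. By Langlands' criterion
\cite[I.4.11]{MW}, the exponents of a square integrable automorphic form satisfy
\begin{equation}\label{neg}
\Re\chi(\varpi_\alpha)<0,\qquad\alpha\in\Delta_P.
\end{equation}
(The criterion is stated for cuspidal exponents. Every exponent along $P$ is the
restriction of a cuspidal exponent along some standard $P'\subset P$.)

(1) Multipliers act on $\mathcal U$ by their values at $\Lambda$. By
Lemma \ref{lem-root}, the minimal polynomial of $S_\eta$ on $\mathcal U$ has
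degree at most $|W|$, and
$\prod_w(e^{\chi(\eta)}-e^{\langle\Lambda,w\eta\rangle})=0$ for every exponent
$\chi$ and all $\eta\in\af_P$. By analyticity one factor vanishes identically in
$\eta$, and the corresponding $w$ lies in $W'$ by \eqref{neg}. So the minimal
polynomial divides $\prod_{w\in W'}(z-e^{\langle\Lambda,w\eta\rangle})^{|W|}$.

(2) Choose $P\ne G$ and $q$ with $\mathcal U\ne0$, and a joint eigenvector in
$\mathcal U$ with exponent $\chi$. Restrict it to $M=M_P(\R)\cap G_\infty$ and
divide by the square root of the modulus character $\delta_P$. The result is
nonzero, and finite under $K_\infty\cap M$ and under the center of the
enveloping algebra of $M$. An irreducible subquotient of the module generated by
its components has a parameter in $W\Lambda$ which restricts to $\chi$ on
$\af_P$. So we may assume that $\Lambda|_{\af_P}=\chi$ and $\Im\Lambda\in\af$.

By \eqref{unitary} there is $w\in W$ with $w\Im\Lambda=\Im\Lambda$ and
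$w\Re\Lambda=\theta\Re\Lambda$. The stabilizer of $\Im\Lambda$ in $W$ is
generated by reflections. If $\Im\Lambda$ were regular, the corresponding roots
would vanish on $\af$, so $w$ would fix $\af$ pointwise. Since $\theta=-1$ on
$\af$, this would give $\Re\Lambda|_\af=0$, contrary to \eqref{neg}.
\end{proof}

Now we construct the weight. Let $\hf'=\hf\cap[\gf_\C,\gf_\C]$, and let
$Y\subset\hf'$ be the lattice of vectors on which all roots take integer values.
It is stable under $W$ and contains the $\varpi_\alpha$. After dividing the
$f_i$ into a bounded number of classes, we may assume that the set
\[
\cR=\{w\varpi_\alpha:\ w\in W,\ \alpha\in\Delta_0,\
\Re\langle\Lambda_i,w\varpi_\alpha\rangle<0\}
\]
is independent of $i$. It lies in an open half-space of $\hf'$. So there are a
unit vector $\xi\in\hf'$ and $0<\varepsilon\le1/2$, depending only on $\cR$,
such that $\cR$ is contained in the convex cone
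$\cC=\{z\in\hf':\langle\xi,z\rangle\ge2\varepsilon|z|\}$. Put
\[
\Phi(y)=(1+\varepsilon^2)|y|-\varepsilon\langle\xi,y\rangle,\qquad y\in\hf'.
\]
This function is subadditive, $\Phi(y)\ge|y|/2$, and
\begin{equation}\label{cone}
\Phi(z)\le(1-\varepsilon^2)|z|,\qquad z\in\cC.
\end{equation}

\begin{lem}\label{lem-geom}
\begin{enumerate}
\item There are $\zeta\in Y$ and finite sets $Y_0,Y_1\subset Y$ such that every
$y\in Y\setminus Y_0$ satisfies either
\begin{equation}\label{caseA}
\Phi(y-\zeta)\le\Phi(y)-1
\end{equation}
or, for some $\eta\in Y_1$,
\begin{equation}\label{caseB}
\Phi(y-j\eta)+j|\eta|\le\Phi(y)-1,\qquad1\le j\le|W|.
\end{equation}
\item There are $\delta>0$ and finitely many pairs $(P,\eta)$, with
$\eta\in Y\cap\af_P\cap\af_0^+$, such that for every $H\in\af_0^+$ of
sufficiently large norm one of these pairs satisfies $H-j\eta\in\af_0^+$ and
$d_P(H-j\eta)\ge\delta|H|$ for $0\le j\le|W|^2$, and
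\begin{equation}\label{caseC}
|H-j\eta|+(1-\varepsilon^2)j|\eta|\le|H|-2C_0-1,\qquad1\le j\le|W|^2.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(1) The gradient $b$ of $\Phi$ at $y\neq0$ satisfies
$|b+\varepsilon\xi|=1+\varepsilon^2$. Hence $|b|\le2$ and
$|b|^2+2\varepsilon\langle b,\xi\rangle>1+\varepsilon^2$. Therefore
\[
\langle b,\xi\rangle\ge\varepsilon/4\qquad\text{or}\qquad
|b|^2\ge1+\varepsilon^2/2.
\]
Fix a large number $s$ and let $\zeta$ be a point of $Y$ nearest to $s\xi$. In
the first case $\langle b,\zeta\rangle\ge2$. In the second case a point
$\eta\in Y$ nearest to $sb/|b|$ satisfies $\langle b,\eta\rangle\ge|\eta|+2$,
and these $\eta$ lie in a finite set. Since
$\Phi(y-z)=\Phi(y)-\langle b,z\rangle+O(1/|y|)$ for bounded $z$, the claim
follows.

(2) Let $H_1\in\af_0^+$ be a unit vector. Define $P$ by
$\Delta_P=\{\alpha:\alpha(H_1)>0\}$, and put
$\eta=\sum_\alpha\lceil s\alpha(H_1)\rceil\varpi_\alpha=sH_1+O(1)$. For large
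$s$ we have $\langle\eta,H_1\rangle>(1-\varepsilon^2)|\eta|+2C_0+2$. Moreover
$\alpha(\eta)=0$ for $\alpha\notin\Delta_P$, and
$|H-j\eta|=|H|-j\langle\eta,H/|H|\rangle+O(1/|H|)$. So this pair works, with
some $\delta>0$, for all large $H\in\af_0^+$ with $H/|H|$ near $H_1$. The unit
sphere is compact, so finitely many pairs suffice.
\end{proof}

Let $\cV$ be the span of the $f_i$. The lattice $Y$ acts on $\cV$ by
\[
U_yf_i=e^{\langle\Lambda_i,y\rangle}f_i,
\]
and this action commutes with multipliers. For a large parameter
$\kappa>2C_\nu$ put
\[
\|f\|_{(\kappa)}^2=\int_X|f|^2e^{-2\kappa h},\qquad
\tn f^2=\sum_{y\in Y}e^{-2\kappa\Phi(y)}\|U_yf\|_{(\kappa)}^2.
\]
The series converges by \eqref{unitary} and defines a Hilbert norm on $\cV$.
Below, all constants are independent of $\mu$ and $\cV$, and any dependence on
$\kappa$ is indicated.

If $m$ is a multiplier of radius $r$, then
$\int_{h<s}|mf|^2\le\|m\|_\infty^2\int_{h<s+r}|f|^2$ by finite propagation.
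Integrating over $s\in\R$ against $2\kappa e^{-2\kappa s}ds$, we get
\begin{equation}\label{weight}
\|mf\|_{(\kappa)}\le e^{\kappa r}\|m\|_\infty\|f\|_{(\kappa)}.
\end{equation}
Also, by \eqref{red1} and Lemma \ref{lem-height}, for $f\in\cV$ and $y$ in a
fixed finite set we have
\begin{equation}\label{slice}
e^{-2\kappa|H|}\int_{\Omega_1}|U_yf(qe^Hg)|^2\,dg
\ll_\kappa e^{2\rho(H)}\tn f^2.
\end{equation}
Now let $m=m'_\mu$ be the multiplier of Lemma \ref{lem-cut} with $r=1/\kappa$,
and put
\[
A=U_{-\zeta}\,m\colon\cV\to\cV.
\]

\begin{lem}\label{lem-key}
For all $f\in\cV$ and all sufficiently large $T$ we have
\begin{multline*}
\tn{Af}^2\le Ce^{-2\kappa}\bigl(\tn{Af}^2+\tn f^2\bigr)
+C_\kappa\,\mu^{n+2}e^{-\delta T}\tn f^2\\
+\sum_{y\in Y_0}\int_{h\le T}|U_yAf|^2e^{-2\kappa h}.
\end{multline*}
\end{lem}

\begin{proof}
Put $F=Af$ and $\phi_y=e^{-2\kappa(\Phi(y)+h)}|U_yF|^2$, so that
$\tn F^2=\sum_y\int_X\phi_y$. The part with $y\in Y_0$ and $h\le T$ is bounded
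by the last term of the asserted inequality. Three parts remain.

\emph{The $y$ which satisfy \eqref{caseA}.} We have $U_yF=mU_{y-\zeta}f$. By
\eqref{weight} and Lemma \ref{lem-cut}(3),
\[
e^{-\kappa\Phi(y)}\|U_yF\|_{(\kappa)}\ll
e^{-\kappa}\,e^{-\kappa\Phi(y-\zeta)}\|U_{y-\zeta}f\|_{(\kappa)}.
\]
So these $y$ contribute $\ll e^{-2\kappa}\tn f^2$.

\emph{The $y$ which satisfy \eqref{caseB}.} On $\cV$ we have
$\cP_\eta(U_\eta)=0$, because of the factor $w=1$ in \eqref{poly}. Thus
$U_yF=-\sum_{j\ge1}c_j^\eta U_{y-j\eta}F$. Since $c_j^\eta$ has radius
$j|\eta|$, \eqref{weight} and \eqref{caseB} give
\[
e^{-\kappa\Phi(y)}\|U_yF\|_{(\kappa)}\ll e^{-\kappa}\sum_{j=1}^{|W|}
e^{-\kappa\Phi(y-j\eta)}\|U_{y-j\eta}F\|_{(\kappa)}.
\]
So these $y$ contribute $\ll e^{-2\kappa}\tn F^2$.

\emph{The part with $y\in Y_0$ and $h>T$.} Let $q\in\cQ$, $g\in\Omega_0$ and
$H\in\af_0^+$ with $|H|\ge T-C_0$. Let $(P,\eta)$ be a pair provided for $H$ by
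Lemma \ref{lem-geom}(2). Since $\cC$ is a convex cone containing $\cR$,
Lemma \ref{lem-exp}(1) applies to every $f_i$ with the same set
$W'=\{w:w\eta\in\cC\}$. Expanding the product and using linearity, we obtain
\begin{equation}\label{outgoing}
(U_yF)_{P,q}(e^Hg)=\sum_{(j,z)}a_{j,z}\,(U_{y+z}F)_{P,q}(e^{H-j\eta}g).
\end{equation}
Here $1\le j\le|W|^2$, $z$ is a sum of $j$ elements of $W'\eta$, and the numbers
$a_{j,z}$ depend only on $\eta$ and $W'$. By \eqref{cone} we have
$\Phi(y+z)\le\Phi(y)+(1-\varepsilon^2)j|\eta|$. Together with \eqref{caseC} this
gives
\begin{equation}\label{descent}
\Phi(y+z)+h(qe^{H-j\eta}g)\le\Phi(y)+h(qe^Hg)-1.
\end{equation}
On both sides of \eqref{outgoing} we replace each constant term by the section
itself. Each of these sections has the form $mU_{y'}f$ with $y'$ in a fixed
finite set. So the errors are bounded by \eqref{pt2}, Lemma \ref{lem-cut}(4) and
\eqref{slice}. With \eqref{descent} we get
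\[
\phi_y(qe^Hg)\le Ce^{-2\kappa}\sum_{(j,z)}\phi_{y+z}(qe^{H-j\eta}g)
+C_\kappa\,\mu^{n+2}e^{2\rho(H)-2\delta|H|}\tn f^2.
\]
Multiply by $e^{-2\rho(H)}$, integrate over $g$ and $H$, and sum over $q$. Apply
\eqref{red2} on the left. On the right, substitute $H-j\eta\in\af_0^+$ for $H$
and apply \eqref{red1}. As there are only finitely many pairs $(P,\eta)$, the
result is
\[
\int_{h>T}\phi_y\le Ce^{-2\kappa}\tn F^2
+C_\kappa\,\mu^{n+2}e^{-\delta T}\tn f^2.
\]
Summing over the finite set $Y_0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-res}]
The eigenvalues of $A$ are $e^{-\langle\Lambda_i,\zeta\rangle}m(\Lambda_i)$. By
Lemmas \ref{lem-exp}(2) and \ref{lem-cut}(2), their absolute values are at least
$c=e^{-C_\nu|\zeta|}\le1$. Apply the Gram--Schmidt process to $f_1,\dots,f_d$
with respect to $\tn\cdot$. In the resulting orthonormal basis $b_1,\dots,b_d$
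the operator $A$ is triangular, so $\tn{Ab_i}\ge c$ for all $i$.

Fix $\kappa$ so large that $Ce^{-2\kappa}\le c^2/4$ in Lemma \ref{lem-key}. Then
choose $T\asymp\log\mu$ with $C_\kappa\mu^{n+2}e^{-\delta T}\le c^2/4$. The
lemma gives
\begin{equation}\label{mass}
\frac{c^2}4\le\sum_{y\in Y_0}\int_{h\le T}|U_yAb_i|^2e^{-2\kappa h},
\qquad i=1,\dots,d.
\end{equation}
Let $y\in Y_0$ and $x=qe^Hg$ with $q\in\cQ$, $H\in\af_0^+$, $g\in\Omega_0$. By
\eqref{pt1}, Lemma \ref{lem-cut}(4) and \eqref{slice}, the linear map
$f\mapsto e^{-\kappa h(x)}(U_yAf)(x)$ from $(\cV,\tn\cdot)$ to $V_\nu$ has
squared norm $\ll\mu^{n-2}e^{2\rho(H)}$. Its rank is at most $\dim\nu$, so
\[
\sum_{i=1}^d|U_yAb_i(x)|^2e^{-2\kappa h(x)}\ll\mu^{n-2}e^{2\rho(H)}.
\]
We sum \eqref{mass} over $i$ and use \eqref{red2}. This yields
\[
d\ll\mu^{n-2}\vol\{H\in\af_0^+:|H|\le T+C_0\}\ll\mu^{n-2}(\log\mu)^{r_0}.
\qedhere
\]
\end{proof}

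\section{The cuspidal spectrum}

The form $B$ is again arbitrary. Let $f_1,f_2,\dots$ now be an orthonormal basis
of $L^2_{\cu}(X,E_\nu)$ consisting of eigensections of $\cZ(\gf_\C)$, with
parameters $\Lambda_i$ and $\Delta_\nu$-eigenvalues
$\lambda_i=|\Lambda_i|^2+O(1)$. We first find an integrable majorant. As in
\cite{Do}, the point is that a cusp form of given frequency is small where the
unipotent orbits are short.

\begin{prop}\label{prop-maj}
The function
$D(x)=\sup_{\mu\ge1}\mu^{-n}\sum_{|\Lambda_i|\le\mu}|f_i(x)|^2$ is integrable
on $X$.
\end{prop}

\begin{proof}
Let $f$ be a finite linear combination of the $f_i$ with $|\Lambda_i|\le\mu$. By
Lemma \ref{lem-cut}(1), with $r$ fixed, $f=m_\mu f'$ for a cusp form $f'$ with
$\|f'\|\le\|f\|$. Given $H\in\af_0^+$, choose $\alpha\in\Delta_0$ with
$\alpha(H)$ maximal. Let $\Delta_P=\{\alpha\}$ and $s=e^{\alpha(H)}$. Since
$f_{P,q}=0$, both \eqref{pt1} and \eqref{pt2} bound $f$ itself. With
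\eqref{red1} we get, for $q\in\cQ$ and $g\in\Omega_0$,
\[
|f(qe^Hg)|^2\ll\mu^n\min\Bigl(1,\frac{\mu^2}{s^2}\Bigr)
\Bigl(\frac1\mu+\frac1s\Bigr)e^{2\rho(H)}\|f\|^2
\le\frac{2\mu^n}{s}\,e^{2\rho(H)}\|f\|^2.
\]
Evaluation at a point has rank at most $\dim\nu$, so
$D(qe^Hg)\ll e^{2\rho(H)-\max_\alpha\alpha(H)}$. Now apply \eqref{red2}.
\end{proof}

Next we show that a section which is concentrated at a point is almost cuspidal.
Let $x\in\tX$, let $K_x\subset G_\infty$ be its stabilizer, and let $v$ be a
vector in the fiber of $E_\nu$ at $x$. Extend $v$ to a section $v(x')$ by
parallel transport along the geodesics from $x$. For $0<t\le1$ put
\[
\tilde u_{t,v}(x')=c_t\,e^{-d(x,x')^2/4t}\,v(x')\quad\text{if }d(x,x')\le t^{1/4},
\]
and $\tilde u_{t,v}(x')=0$ otherwise. The constant $c_t>0$ is chosen so that the
$K_x$-equivariant linear map $v\mapsto\tilde u_{t,v}$ is an isometry into
$L^2(\tX,E_\nu)$. Let $u_{t,v}=\sum_{\gamma\in\Gamma}\gamma\tilde u_{t,v}$. For
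small $t$ this section has norm $|v|$ in $L^2(X,E_\nu)$.

\begin{prop}\label{prop-local}
For almost every $x$ and every $v$, the distance from $u_{t,v}$ to
$L^2_{\cu}(X,E_\nu)$ tends to zero as $t\to0$.
\end{prop}

Summation over the fibers of a finite covering $\Gamma'\bs\tX\to X$ is a bounded
operator. It preserves cuspidality and maps $u_{t,v}$ for $\Gamma'$ to $u_{t,v}$
for $\Gamma$. So for the proof we may assume that $\Gamma=G(\Q)\cap K_f$, where
$K_f=\prod_pK_p$ is an open compact subgroup of $G(\A_f)$. Then $L^2(X,E_\nu)$
is the direct summand of
\[
\cH=\bigl(L^2(A_GG(\Q)\bs G(\A)/K_f)\otimes V_\nu\bigr)^{K_\infty}
\]
which belongs to one connected component. An element of $\cH$ is cuspidal if and
only if it is cuspidal on each component \cite[4.3, 4.4]{BJ}.

Choose a prime $p$ such that $G$ has a split maximal torus
$\mathbf T\supset S_0$ over $\Q_p$ and $K_p$ is hyperspecial and attached to a
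point in the apartment of $\mathbf T$. Almost every prime at which $G$ splits
has this property. We identify the Weyl group of $\mathbf T$ with $W$. Let $G^+$
be the product of the $\Q$-isotropic almost $\Q$-simple factors of the derived
group, and let $L$ be the lattice of cocharacters of $\mathbf T\cap G^+$. Let
$\cT$ be the span of the characteristic functions of the sets $K_p\ell(p)K_p$,
$\ell\in L$.

For an unramified character $\chi$ of $\mathbf T(\Q_p)$, let $\hat\tau(\chi)$ be
the eigenvalue of $\tau\in\cT$ on the spherical vector of $\Ind\chi$. By the
Satake isomorphism and its triangularity \cite[\S4.2]{Ca}, $\tau\mapsto\hat\tau$
identifies $\cT$ with the algebra of $W$-invariant linear combinations of the
functions $\chi(\ell(p))$, $\ell\in L$. By Macdonald's formula
\cite[Ch.~5]{Mac},
\begin{equation}\label{macd}
\tau(1)=\int\hat\tau(\chi)\,d\mu_p(\chi),
\end{equation}
where $\mu_p$ is a probability measure on the compact torus of unitary $\chi$,
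absolutely continuous with respect to Haar measure. The algebra $\cT$ and the
multipliers generate a commutative $*$-algebra of bounded operators on $\cH$.

Let $P$ be a maximal standard parabolic subgroup, $\Delta_P=\{\alpha\}$, and let
$\ell\in L$ be a cocharacter of $S_0$ which is a positive multiple of
$\varpi_\alpha$. Put $\eta=(\log p)\ell\in\af_P$. Let $\cP'_\ell\in\cT[z]$ be
the polynomial with Satake transform
\[
\prod_{w\in W}\bigl(z-\chi((w\ell)(p))^{-1}\bigr),
\]
and let $\aleph_P$ be the resultant of $\cP_\eta$ and $\cP'_\ell$. The next
lemma is the basic observation of Lindenstrauss and Venkatesh \cite{LV}, in our
setting.

\begin{lem}\label{lem-LV}
If $\ell$ is sufficiently divisible, then for every $f\in\cH$ the constant term
of $\aleph_Pf$ along $P$ vanishes.
\end{lem}

\begin{proof}
The operator $\aleph_P$ commutes with taking the constant term. So it suffices
to show that it annihilates the locally square integrable sections on
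$A_GN_P(\A)M_P(\Q)\bs G(\A)/K_f$. The element $a=\ell(p)$ is rational and
central in $M_P$. Write $a=a_\infty a_pa'$, where $a'$ is the component away
from $\infty$ and $p$. Then $a'$ lies in a compact subgroup of $G(\A_f)$. After
replacing $\ell$ by a multiple, we therefore have $g^{-1}a'g\in K_f$ for $g$ in
a set of representatives of the finite set $P(\A_f)\bs G(\A_f)/K_f$.

Left translation by $a'$ is then trivial on our sections, and so is left
translation by $a$. Put $(S'f)(g)=\delta_P(a_p)^{-1/2}f(a_pg)$. Since
$a_\infty=e^\eta$ and $\delta_P(a_\infty)\delta_P(a_p)=1$, we get $S_\eta S'=1$.
The proof of Lemma \ref{lem-root} applies over $\Q_p$, with Satake parameters in
place of infinitesimal characters, and shows that $\cP'_\ell(S'^{-1})=0$. Hence
$S_\eta$ is a root of both $\cP_\eta$ and $\cP'_\ell$. The resultant lies in the
ideal generated by these two polynomials, so it acts by zero.
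\end{proof}

We fix such an $\ell$ for each $P$. Then $\aleph=\prod_P\aleph_P$ has cuspidal
image. As $\aleph$ is normal, its kernel contains the orthogonal complement of
the cusp forms in $\cH$.

Write $\tX$ as the product of a Euclidean space and a symmetric space $\tX_0$ of
noncompact type. Call $x\in\tX$ \emph{generic} if every $\gamma\in G(\Q)$ which
fixes the projection of $x$ to $\tX_0$ acts trivially on $\tX_0$. Since $G(\Q)$
is countable, almost every point is generic.

\begin{lem}\label{lem-indep}
Let $x$ be generic and $|v|=1$. For every multiplier $m$ and every $\tau\in\cT$,
\[
(m\tau u_{t,v},u_{t,v})=\tau(1)\,(mu_{t,v},u_{t,v})+o(1),\qquad t\to0.
\]
\end{lem}

\begin{proof}
We may assume that $\tau$ is the characteristic function of $K_p\ell(p)K_p$ with
$0\ne\ell\in L$, so that $\tau(1)=0$. By unfolding,
\[
(m\tau u_{t,v},u_{t,v})=\sum_{\gamma\in G(\Q)\cap K_f\ell(p)K_f}
(\gamma\tilde u_{t,v},m^*\tilde u_{t,v}),
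\]
where $\ell(p)$ is placed at $p$ and the inner products on the right are taken
on $\tX$. The sum runs over finitely many cosets of $\Gamma$. By finite
propagation only finitely many $\gamma$, independent of $t$, contribute. We show
that each term tends to zero.

First, $\gamma$ acts nontrivially on $\tX_0$. Otherwise $\Ad\gamma$ would be
trivial on all noncompact simple ideals of $\gf$. Its fixed space is defined
over $\Q$, so it would contain $\Lie G^+$. Then the restriction of $\Ad\ell(p)$
to $\Lie G^+(\Q_p)$ would lie in the compact image of $K_p$, which is impossible
for $\ell\neq0$. As $x$ is generic, $\gamma$ moves the projection of $x$ to
$\tX_0$. Hence the orbit $K_x\gamma x$ is infinite.

Given $N$, choose $k_1,\dots,k_N\in K_x$ such that the points $k_j\gamma x$ are
distinct. For small $t$ the sections $k_j\gamma\tilde u_{t,v}$ have disjoint
supports, so they are orthonormal. Let $(v_i)$ be an orthonormal basis of the
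fiber at $x$. By equivariance, for each $j$,
\[
|(\gamma\tilde u_{t,v},m^*\tilde u_{t,v})|^2
=|(k_j\gamma\tilde u_{t,v},m^*\tilde u_{t,k_jv})|^2
\le\sum_i|(k_j\gamma\tilde u_{t,v},m^*\tilde u_{t,v_i})|^2.
\]
Sum over $j$. By Bessel's inequality, the left hand side is at most
$\dim(\nu)\|m\|_\infty^2/N$ for small $t$. Since $N$ is arbitrary, the lemma
follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-local}]
Let $x$ be generic and $|v|=1$. Let $\mathbf c$ be the list of the non-leading
coefficients of the monic polynomials $\cP_\eta$, for all maximal $P$, and let
$\mathbf c'$ be the corresponding list for the $\cP'_\ell$. These are commuting
bounded normal operators on $\cH$. Let $\sigma_t$ be the joint spectral measure
of $(\mathbf c,\mathbf c')$ in the vector $u_{t,v}$. For small $t$ it is a
probability measure on a fixed compact set. Let $Z$ be the closed set on which
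the product of the resultants vanishes. Then $\sigma_t(Z)$ is the squared norm
of the projection of $u_{t,v}$ to $\ker\aleph$. So it suffices to show that
$\sigma_t(Z)\to0$.

Let $\sigma$ be a weak limit of $\sigma_t$ along a sequence $t\to0$. By
Lemma \ref{lem-indep} and \eqref{macd}, all mixed moments of $\sigma$ factor.
Hence $\sigma$ is a product measure, whose second factor is the image of $\mu_p$
under $\widehat{\mathbf c}{}'$. Fix a value of $\mathbf c$. The resultant for
$P$ then vanishes only if some $\chi((w\ell)(p))^{-1}$ is a root of a given
monic polynomial. Since $\ell\ne0$, these $\chi$ form a set of Haar measure
zero. By Fubini's theorem $\sigma(Z)=0$. As $Z$ is closed, $\sigma_t(Z)\to0$
along the sequence. Every sequence has a weakly convergent subsequence, so the
proposition follows.
\end{proof}

\section{Proof of the main theorem}

The space $L^2_{\res}(X,E_\nu)$ has an orthonormal basis of eigensections of
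$\cZ(\gf_\C)$. For $\lambda\ge2$, those with $\Delta_\nu$-eigenvalue at most
$\lambda$ have parameters of norm $O(\sqrt\lambda)$. So \eqref{resid} follows
from Proposition \ref{prop-res}.

To prove \eqref{weyl}, let $H_t(x',x)$ be the kernel of $e^{-t\Delta_\nu}$ on
$X$. For fixed $x$, for $x'$ near $x$ and for a unit vector $v$ in the fiber at
$x$, the local heat asymptotics state that
\[
H_t(x',x)v=(4\pi t)^{-n/2}e^{-d(x,x')^2/4t}\bigl(v(x')+O(d(x,x')+t)\bigr)+O(1)
\]
as $t\to0$. (See \cite[Ch.~2]{BGV}. The statement carries over from compact to
complete manifolds by finite propagation speed \cite{CGT}.) It follows that
\[
\|H_t(\cdot,x)v\|^2=(H_{2t}(x,x)v,v)\sim(8\pi t)^{-n/2},\qquad
(H_t(\cdot,x)v,u_{t,v})\sim(8\pi t)^{-n/4}.
\]
Hence $(8\pi t)^{n/4}H_t(\cdot,x)v-u_{t,v}\to0$ in $L^2(X,E_\nu)$. By
Proposition \ref{prop-local}, for almost every $x$ the norm of the cuspidal
projection of $(8\pi t)^{n/4}H_t(\cdot,x)v$ tends to $1$. We expand this
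projection in the basis $(f_i)$, sum the squared norms over an orthonormal basis
of vectors $v$, and replace $2t$ by $t$. This gives
\[
\lim_{t\to0}\,(4\pi t)^{n/2}\sum_ie^{-t\lambda_i}|f_i(x)|^2=\dim(\nu)
\]
for almost every $x\in X$. By partial summation, the expression under the limit
is $\ll D(x)$ for $0<t\le1$. By Proposition \ref{prop-maj} and dominated
convergence,
\[
\sum_ie^{-t\lambda_i}\sim\frac{\dim(\nu)\vol(X)}{(4\pi)^{n/2}}\,t^{-n/2},
\qquad t\to0.
\]
By Karamata's theorem \cite[XIII.5]{Fe}, a relation
$\sum_ie^{-t\lambda_i}\sim Ct^{-n/2}$ implies
$\#\{i:\lambda_i\le\lambda\}\sim C\lambda^{n/2}/\Gamma(\frac n2+1)$. This is
\eqref{weyl}, and Theorem \ref{main} is proved. \qed

\end{document}
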